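\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Calabi quasimorphisms and the Bohr--Sommerfeld condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
On a closed symplectic manifold fibered by Lagrangian tori, a continuous Calabi quasimorphism defines a measure on the base. We prove that this measure obeys a quantization rule, however the quasimorphism was constructed. If the quasimorphism is monotone, the measure is carried by the closed orbits of every integral parallel vector field, and the mean period is at most a universal multiple of the normalized defect. For certain integral symplectic forms this confines the measure to rational values of the actions. The same method shows that an invariant symplectic form on the Kodaira--Thurston manifold admits no Calabi quasimorphism, continuous or not, unless its class is a multiple of a rational one. We do not settle the existence problem for the standard torus.
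\end{abstract}

\tableofcontents

\section{Introduction and results}

A real function $\mu$ on a group is a \emph{quasimorphism} if its defect
$$D(\mu)=\sup_{f,g}|\mu(fg)-\mu(f)-\mu(g)|$$
is finite. All quasimorphisms below are \emph{homogeneous}, that is, $\mu(f^k)=k\mu(f)$ for $k\in\Z$. Such a function is additive on commuting elements.

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and let $\tG$ be the universal cover of its Hamiltonian group. Write $\tilde\psi_H\in\tG$ for the element generated by $H:M\times[0,1]\to\R$. An open set $U$ is \emph{displaceable} if some Hamiltonian diffeomorphism moves it off its closure. Following Entov and Polterovich \cite{EP1}, we call $\mu:\tG\to\R$ a \emph{Calabi quasimorphism} if
$$\mu(\tilde\psi_H)=\int_0^1\!\!\int_M H_t\,\omega^n\,dt$$
whenever all the $H_t$ are supported in one displaceable open set. It is \emph{continuous} if $\mu(\tilde\psi_{H_i})\to\mu(\tilde\psi_H)$ whenever smooth Hamiltonians $H_i$ converge uniformly to a smooth $H$.

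Entov and Polterovich constructed such quasimorphisms on monotone manifolds with semi-simple quantum homology. They expected monotonicity to be removable and semi-simplicity to be essential. This paper concerns necessary conditions: what does the mere existence of a Calabi quasimorphism force? For Lagrangian torus bundles the answer turns out to be arithmetic.

\subsection{A quantization rule}

Given a Calabi quasimorphism $\mu$, put $\vol M=\int_M\omega^n$ and
\begin{equation}\label{eq-zeta}
\delta=\frac{D(\mu)}{\vol M},\qquad
\zeta(H)=\frac1{\vol M}\Big(\int_0^1\!\!\int_M H_t\,\omega^n\,dt-\mu(\tilde\psi_H)\Big).
\end{equation}
We say that $\mu$ is \emph{monotone} if it is continuous and $\zeta(F)\le\zeta(H)$ for all autonomous $F\le H$. The quasimorphisms coming from quantum homology are monotone, and for them $\zeta$ is the associated symplectic quasi-state \cite{EP2,E}.

Let $E\to B$ be a smooth bundle with Lagrangian torus fibers, where $E$ is a closed connected symplectic manifold. Let $N$ be any closed connected symplectic manifold, possibly a point. Set $M=E\times N$, and let $\pi:M\to B$ be the projection. If $\mu$ is continuous, there is a unique finite signed Borel measure $\nu$ on $B$ such that
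$$\zeta(u\circ\pi)=\int_B u\,d\nu\qquad\text{for all }u\in C^\infty(B)$$
(Section \ref{sec-zeta}). It has total mass $1$, and it is positive when $\mu$ is monotone.

The base carries local action coordinates $I_j$, whose Hamiltonian flows have period $1$. An \emph{integral parallel field} is a non-zero vector field $V$ on $B$ with constant integer components in every action chart. Let $\per(b)\in(0,+\infty]$ be the minimal period of the $V$-orbit of $b$.

\begin{thm}\label{thm-main}
Let $\mu$ be a continuous Calabi quasimorphism for $M=E\times N$, and let $V$ be an integral parallel field on $B$. Let $A_1,\dots,A_k\subset B$ be pairwise disjoint Borel sets invariant under the flow of $V$. Let $R_1,\dots,R_k$ be positive real numbers with $\per\ge R_j$ on $A_j$. Then
$$\sum_{j=1}^k R_j\,|\nu(A_j)|\le 1600\,\delta .$$
\end{thm}

\begin{cor}\label{cor-main}
In this setting $V$ has a closed orbit of period at most $1600\,\delta$. If $\mu$ is monotone, then $\nu$ is carried by the closed orbits of $V$, and
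$$\int_B\per\,d\nu\le1600\,\delta .$$
\end{cor}

Both statements are proved in Section \ref{sec-proof}.

\begin{rem}
1) The measure $\nu$ is not assumed to be invariant under $V$. The constant is independent of $E$, $N$, $V$ and the dimension, and we have not tried to optimize it.

2) When $E$ is symplectically aspherical and its fibers are $\pi_1$-injective, no fiber is displaceable. The theorem then forces $\nu$ to vanish on sets of fibers to which the Calabi property does not directly apply.
\end{rem}

\subsection{Applications and discussion}

\subsubsection{Quantization of the actions}

Write $\T^k=\R^k/\Z^k$. Let $g(x)=Ax+v$ be an affine automorphism of $\T^k$, with $A\in GL(k,\Z)$. Let $E_g$ be the quotient of $\T^k\times\T^k\times\R\times\T^1$ by
$$(x,\theta,t,s)\sim\big(g(x),(A^{T})^{-1}\theta,t-1,s\big),$$
with the symplectic form $\sum dx_j\wedge d\theta_j+dt\wedge ds$. This is an instance of Thurston's construction \cite{Th}. The coordinates $(x,t)$ define a Lagrangian torus bundle over the mapping torus $B_g$ of $g$, and $x_j$ is the action of the cycle $\theta_j$. For $v=0$ the symplectic form is integral (Section \ref{sec-Eg}).

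\begin{thm}\label{thm-Eg}
Let $M=E_g\times N$.
\begin{itemize}
\item[(a)] Let $g(x_1,x_2)=(x_1,x_2+x_1)$, so that $x_1$ is a circle-valued function on $M$. For every monotone Calabi quasimorphism there are weights $m_r\ge0$, $r\in\Q/\Z$, with sum $1$, such that
$$\zeta(f\circ x_1)=\sum_{r\in\Q/\Z}m_r f(r)\qquad\text{for all }f\in C^\infty(\T^1).$$
They satisfy $\sum_r q(r)\,m_r\le1600\,\delta$, where $q(r)$ is the denominator of $r$.
\item[(b)] Let $v=0$, and assume that no eigenvalue of $A$ is a root of unity. For every monotone Calabi quasimorphism, $\nu$ is carried by the countably many circles in $B_g$ on which all the actions $x_1,\dots,x_k$ are rational.
\item[(c)] If $g$ has no periodic points, there is no continuous Calabi quasimorphism. An example is $g(x_1,x_2)=(x_1+\alpha,x_2+x_1)$ with $\alpha\notin\Q$.
\end{itemize}
\end{thm}

The Bohr--Sommerfeld condition of level $q$ requires actions to lie in $\frac1q\Z$ (see \cite{GS}). Parts (a) and (b) say that the distinguished actions satisfy this condition at some level, $\nu$-almost surely. In (a) the normalized defect bounds the expected level.

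\subsubsection{The Kodaira--Thurston manifold}

Let $KT$ be the quotient of $\R^4$ by the group generated by the unit translations in $y,z,w$ and the map $(x,y,z,w)\mapsto(x+1,y,z+y,w)$. Put $\gamma=dz-x\,dy$. The invariant symplectic forms on $KT$ are
\begin{equation}\label{eq-KT}
dx\wedge(a_1\gamma+a_2\,dw)+dy\wedge(b_1\gamma+b_2\,dw)+e\,dx\wedge dy,
\end{equation}
where $a_1b_2\ne a_2b_1$. The class of such a form is a multiple of a rational class exactly when $(a_1,a_2,b_1,b_2)$ is a multiple of a rational vector. In the next result no continuity is assumed.

\begin{thm}\label{thm-KT}
Equip $KT$ with a form \eqref{eq-KT} for which $(a_1,a_2,b_1,b_2)$ is not a multiple of a rational vector. Then, for every closed $N$, there is no Calabi quasimorphism on the group $\tG$ of $KT\times N$.
\end{thm}

Theorems \ref{thm-Eg} and \ref{thm-KT} are proved in Section \ref{sec-examples}.

\subsubsection{Earlier work}

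The construction of \cite{EP1} needs only a field summand in quantum homology, as McDuff observed (see \cite{EP3}). It was extended to deformed quantum homology by Usher \cite{U} and by Fukaya, Oh, Ohta and Ono \cite{FOOO}. None of these constructions applies to an aspherical manifold. Py \cite{Py1,Py2} built Calabi quasimorphisms on surfaces of positive genus by two-dimensional methods. Entov's survey \cite{E} discusses the existence and uniqueness problems. The measures that quasi-states induce on moment polytopes, and the passage of quasimorphisms to reduced spaces, were studied by Borman \cite{Bo}.

The closest published relative of our main estimate is the Poisson bracket inequality of Entov, Polterovich and Zapolsky \cite{EPZ}. It shows that a partition of unity with displaceable supports cannot have small brackets. We use the same principle in a local form. The cut-off in Section \ref{sec-tube} is the one used in Banyaga's fragmentation lemma \cite{Ban}, and the cross-section in Section \ref{sec-proof} is the classical one from ergodic theory \cite{Am}. The idea that irrational periods destroy symplectic rigidity goes back to Zehnder's tori \cite{Z}.

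\subsubsection{What is not proved}

The main problem in this direction is whether the standard torus $\T^{2n}$, $n\ge2$, carries a continuous Calabi quasimorphism. We fall short of solving it, and we exhibit no integral symplectic manifold whose group $\tG$ has no Calabi quasimorphism. For the standard fibration of the torus every integral parallel field has period at most $1$, so Theorem \ref{thm-main} gives only a lower bound on the defect. Likewise, we do not know whether the manifolds in Theorem \ref{thm-Eg}(a),(b) carry monotone Calabi quasimorphisms. Those statements are constraints that any construction would have to meet.

\section{Symplectic preliminaries}

\subsection{The functional $\zeta$}\label{sec-zeta}

Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$, so that $X_FH=-X_HF$. The flow of $H$ is denoted by $\psi_H^\tau$. The path $\psi^\tau_F\psi^\tau_H$ is generated by $(F\#H)_\tau=F_\tau+H_\tau\circ(\psi_F^\tau)^{-1}$.

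For any Calabi quasimorphism, the functional \eqref{eq-zeta} has the following properties.
\begin{itemize}
\item[(Z1)] $|\zeta(F\#H)-\zeta(F)-\zeta(H)|\le\delta$.
\item[(Z2)] $\zeta(H)=0$ if all the $H_\tau$ are supported in one displaceable open set.
\item[(Z3)] $\zeta(F+H)=\zeta(F)+\zeta(H)$ if $F$ and $H$ are supported, for all times, in two disjoint compact sets. The same holds if $F$ and $H$ are autonomous and Poisson commute.
\item[(Z4)] $\zeta(K)=K$ for every constant $K$.
\end{itemize}
The integral term in \eqref{eq-zeta} is additive under $\#$, which gives (Z1). Property (Z2) is the Calabi property. In (Z3) we have $F\#H=F+H=H\#F$, so $\tilde\psi_F$ and $\tilde\psi_H$ commute. Property (Z4) holds because constants generate the identity.

Functions pulled back from $B$ Poisson commute, so $u\mapsto\zeta(u\circ\pi)$ is additive. If $\mu$ is continuous, this map is continuous in the uniform norm, and hence is a bounded linear functional. The Riesz theorem gives the measure $\nu$, and (Z4) gives $\nu(B)=1$.

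\subsection{Tubes}

Fix an integral parallel field $V$, with flow $\varphi^t$. Since $B$ is compact and $V$ has no zeros, the function $\per$ is lower semicontinuous and bounded away from zero.

\begin{defin}
A \emph{tube of size $T$} is an open set $O\subset B$ with the following data:
\begin{itemize}
\item a diffeomorphism $(t,z):O\to(-5T,5T)\times Z$ under which $V=\partial/\partial t$;
\item a smooth function $\vartheta:\pi^{-1}(O)\to\R/\Z$ such that
\begin{equation}\label{eq-angle}
X_{u\circ\pi}\,\vartheta=(Vu)\circ\pi\qquad\text{for all }u\in C^\infty(O).
\end{equation}
\end{itemize}
Its \emph{core} is $\{|t|\le T\}$. We identify $Z$ with $\{t=0\}$.
\end{defin}

\begin{lemma}\label{lem-tube}
If $\per(b)>10T$, there is a tube of size $T$ with $b\in Z$.
\end{lemma}

\begin{proof}
The arc $\varphi^{[-5T,5T]}(b)$ is embedded. For a small open disk $Z$ through $b$ transverse to $V$, the map $(t,z)\mapsto\varphi^t(z)$ therefore embeds $(-5T,5T)\times Z$ onto an open set $O$.

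Since $O$ is contractible, the action functions $I_j$ are defined on all of $O$, and their flows make the part of $E$ over $O$ a trivial principal torus bundle \cite{Du}. A trivialization gives circle-valued functions $\theta_j$ with $X_{I_i\circ\pi}\theta_j=\delta_{ij}$. Write $V=\sum m_j\,\partial/\partial I_j$ with $m_j\in\Z$, and put $\vartheta=\sum m_j\theta_j$. Then \eqref{eq-angle} follows from $X_{u\circ\pi}=\sum(\partial u/\partial I_i)\,X_{I_i\circ\pi}$.
\end{proof}

We will need the flow of a Hamiltonian $f(\vartheta)\cdot(u\circ\pi)$, where $u$ has compact support in $O$. By \eqref{eq-angle} and antisymmetry, the base point $b$ and the angle $\vartheta$ of a trajectory satisfy
\begin{equation}\label{eq-flow}
\dot b=-f'(\vartheta)\,u(b)\,V(b),\qquad \dot\vartheta=f(\vartheta)\,(Vu)(b).
\end{equation}

\section{The tube estimate}\label{sec-tube}

In this section $\mu$ is any Calabi quasimorphism.

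\subsection{Displacing a sector of the core}

\begin{lemma}\label{lem-displace}
Let $K$ be a compact subset of the core of a tube, and let $J\ne\R/\Z$ be a closed arc. Then $\pi^{-1}(K)\cap\vartheta^{-1}(J)$ lies in a displaceable open subset of $M$.
\end{lemma}

\begin{proof}
Choose an open arc $J'\supset J$ whose closure is not the whole circle, and a smooth $f:\R/\Z\to\R$ with $f'=-3T$ on $J'$. Choose a relatively compact open set $Z'\subset Z$ containing $z(K)$, and $\kappa\in C_c^\infty(Z)$ equal to $1$ on $Z'$. Let $\beta\in C_c^\infty((-5T,5T))$ equal $1$ on $[-9T/2,9T/2]$. The function $f(\vartheta)\beta(t)\kappa(z)$ extends by zero to a Hamiltonian on $M$. Put
$$U=\{|t|<5T/4,\ z\in Z',\ \vartheta\in J'\}.$$
By \eqref{eq-flow}, a trajectory starting in $U$ has constant $z$ and $\vartheta$, and has $\dot t=3T$, as long as $|t|<9T/2$. At time $1$ it therefore has $7T/4<t<17T/4$. The closure of $U$ lies in $\{|t|\le5T/4\}$, so $U$ is displaced.
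\end{proof}

\subsection{Functions with bounded slope}

\begin{prop}\label{prop-tube}
Let $u_1,\dots,u_l\in C^\infty(B)$ have pairwise disjoint supports. Assume that each $u_i$ is supported in the core of some tube and satisfies $|Vu_i|\le1/8$. Then
$$\big|\zeta\big((u_1+\dots+u_l)\circ\pi\big)\big|\le\delta .$$
\end{prop}

The tubes may overlap and may have different sizes. The bound does not depend on $l$ or on the derivatives of $u_i$ transverse to $V$.

\begin{proof}
Choose a smooth $\rho:\R/\Z\to[0,1]$ which equals $1$ on $[-1/4,1/4]$ and is supported in $[-1/3,1/3]$. Let $\vartheta_i$ be the angle of the $i$-th tube, and let $C_i=\pi^{-1}(\supp u_i)$. Define
$$F_i=\rho(\vartheta_i)\,(u_i\circ\pi),\qquad
H_{i,\tau}=\big((1-\rho(\vartheta_i))\,(u_i\circ\pi)\big)\circ\psi^\tau_{F_i}.$$
Then $F_i\#H_i=u_i\circ\pi$.

The function $F_i$ is supported in $C_i\cap\vartheta_i^{-1}[-1/3,1/3]$. In particular, its flow preserves $C_i$. By \eqref{eq-flow}, this flow changes $\vartheta_i$ by at most $1/8$ during the time interval $[0,1]$. Hence $H_{i,\tau}$ is supported in $C_i\cap\vartheta_i^{-1}[1/8,7/8]$ for all $\tau\in[0,1]$. Lemma \ref{lem-displace} and (Z2) give $\zeta(F_i)=\zeta(H_i)=0$.

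Put $F=\sum F_i$ and $H=\sum H_i$. The sets $C_i$ are disjoint, so $F\#H=\sum u_i\circ\pi$, and (Z3) gives $\zeta(F)=\zeta(H)=0$. One application of (Z1) finishes the proof.
\end{proof}

\section{Proof of the quantization rule}\label{sec-proof}

A function of slope $1/8$ on an orbit segment of length comparable to $R$ can have height comparable to $R$. We will write a multiple of the indicator of $A_j$ as a sum of two families of such functions. These will only be Borel in the transverse direction, so an approximation step is needed.

\subsection{A cross-section}

Let $A\subset B$ be an invariant Borel set on which $\per\ge R$. Put $r=R/40$ and $T=3r$. Then $10T<R$, so Lemma \ref{lem-tube} applies at every point of $A$.

\begin{lemma}\label{lem-section}
There are countably many tubes $O_i\cong(-5T,5T)\times Z_i$ and disjoint Borel sets $Y_i\subset A\cap Z_i$ with the following properties. Every orbit in $A$ visits $Y=\bigcup Y_i$ at arbitrarily large positive and negative times. The return time $\sigma:Y\to\R$ is a Borel function with values in $(r,3r]$.
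\end{lemma}

\begin{proof}
The open subsets $\{|t|<r/2\}$ of the tubes of size $T$ cover $A$. Pass to a countable subcover, and define inductively
$$Y_i=(A\cap Z_i)\setminus\varphi^{[-r,r]}(Y_1\cup\dots\cup Y_{i-1}).$$
These sets are Borel, because $\varphi^{[-r,r]}(Y_i)$ is the product $[-r,r]\times Y_i$ in the coordinates of $O_i$.

Suppose that $y\in Y_i$ and $\varphi^s(y)\in Y_{i'}$, where $0<s\le r$. The definition excludes $i\ne i'$. The case $i=i'$ is impossible as well, since $\varphi^s(y)$ has $t$-coordinate $s$ in $O_i$. Thus successive visits to $Y$ are more than $r$ apart.

Every point of $A$ is within time $r/2$ of some $A\cap Z_i$, and every point of $A\cap Z_i$ is within time $r$ of $Y$. So every orbit segment in $A$ of duration $3r$ meets $Y$.

Finally, for $0<a\le3r$ the set $\{\sigma\le a\}$ equals $Y\cap\bigcup_i\varphi^{[-a,0)}(Y_i)$, which is Borel.
\end{proof}

\subsection{Splitting an indicator function}\label{sec-split}

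Choose a smooth $\chi:\R\to[0,1]$ which equals $1$ on $[-r/20,r/20]$, is supported in $[-r/2,r/2]$, and satisfies $|\chi'|\le5/(2r)$. For $s>r$ put
$$h(t,s)=\begin{cases}1-\chi(t)-\chi(t-s),&0\le t\le s,\\ 0,&\text{otherwise.}\end{cases}$$
The function $h$ is smooth and takes values in $[0,1]$. It satisfies $|\partial h/\partial t|\le5/(2r)$, and it vanishes unless $r/20\le t\le s-r/20$.

For $y\in Y$ consider the orbit segments
$$S'_y=\varphi^{[-r/2,\,r/2]}(y),\qquad S''_y=\varphi^{[r/20,\ \sigma(y)-r/20]}(y).$$
The segments $S'_y$ are pairwise disjoint, and so are the segments $S''_y$. Define Borel functions on $B$ by
$$w'(\varphi^ty)=\chi(t)\ \text{ on }S'_y,\qquad w''(\varphi^ty)=h(t,\sigma(y))\ \text{ on }S''_y,$$
and by zero elsewhere. Each point of $A$ is uniquely of the form $\varphi^t(y)$ with $y\in Y$ and $0\le t<\sigma(y)$. Therefore
\begin{equation}\label{eq-split}
w'+w''=\mathbf 1_A .
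\end{equation}

\subsection{Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}}

Apply the construction above to each pair $(A_j,R_j)$, obtaining $r_j$, $w'_j$ and $w''_j$. Put
$$c_j=\pm\frac{r_j}{20}=\pm\frac{R_j}{800},$$
with the sign chosen so that $c_j\,\nu(A_j)\ge0$. Set $W'=\sum c_jw'_j$ and $W''=\sum c_jw''_j$.

\begin{lemma}\label{lem-approx}
$\big|\int W'\,d\nu\big|\le\delta$ and $\big|\int W''\,d\nu\big|\le\delta$.
\end{lemma}

\begin{proof}
We treat $W''$. The proof for $W'$ is the same, with $\chi(t)$ in place of $h(t,\sigma)$ and $S'_y$ in place of $S''_y$.

List the tubes belonging to all the sets $A_j$ in one sequence, and write $j(i)$ for the index of the set to which the $i$-th tube belongs. For $X\subset Y_i$ put $S(X)=\bigcup_{y\in X}S''_y$. The Borel sets $S(Y_i)$ are pairwise disjoint. For equal values of $j(i)$ this was noted in Section \ref{sec-split}. For different values it holds because the $A_j$ are disjoint and invariant.

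Fix $\epsilon>0$. The measure $|\nu|$ is finite, so we may discard all but finitely many $i$ while removing a set of $|\nu|$-measure less than $\epsilon$. For each remaining $i$, restrict $|\nu|$ to the core of $O_i$ and project it to $Z_i$. Lusin's theorem for these projected measures gives compact sets $K_i\subset Y_i$ on which $\sigma$ is continuous and for which
$$\sum_i|\nu|\big(S(Y_i\setminus K_i)\big)<\epsilon .$$
The sets $S(K_i)$ are compact and pairwise disjoint. Let $W_\epsilon$ equal $W''$ on their union and $0$ elsewhere. Since $W''$ is bounded, it suffices to prove $|\int W_\epsilon\,d\nu|\le\delta$.

Fix $i$ with $K_i\ne\emptyset$, and write $r=r_{j(i)}$. On $K_i$ the function $\sigma$ takes values in some interval $[r',3r]$ with $r'>r$. Choose smooth functions $\sigma_l:Z_i\to[r',3r]$ converging to $\sigma$ uniformly on $K_i$. Choose $\kappa_l\in C_c^\infty(Z_i)$ with $0\le\kappa_l\le1$ and $\kappa_l=1$ on $K_i$. We take its support so small that every point $z$ of the support is within $1/l$ of some $z'\in K_i$ with $|\sigma_l(z)-\sigma_l(z')|<1/l$. Put
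$$u_{i,l}(t,z)=c_{j(i)}\,\kappa_l(z)\,h\big(t,\sigma_l(z)\big).$$
This function is smooth and is supported in the core of $O_i$, and
$$|Vu_{i,l}|\le\frac r{20}\cdot\frac5{2r}=\frac18 .$$

As $l\to\infty$, the support of $u_{i,l}$ eventually lies in any given neighborhood of $S(K_i)$. So for large $l$ the supports for different $i$ are disjoint, and Proposition \ref{prop-tube} gives
$$\Big|\int\sum_iu_{i,l}\,d\nu\Big|\le\delta .$$
The integrands are uniformly bounded and converge pointwise to $W_\epsilon$. Dominated convergence completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-main}:}
By \eqref{eq-split} and Lemma \ref{lem-approx},
$$\frac1{800}\sum_jR_j|\nu(A_j)|=\sum_jc_j\,\nu(A_j)=\int(W'+W'')\,d\nu\le2\delta .$$
\hfill$\square$

\medskip
\noindent{\bf Proof of Corollary \ref{cor-main}:}
Take $k=1$ and $A_1=B$. Since $\nu(B)=1$, every real lower bound for $\per$ is at most $1600\,\delta$. By lower semicontinuity the infimum of $\per$ is attained, which proves the first claim.

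Suppose now that $\nu\ge0$. Taking $A_1=\{\per=\infty\}$ and letting $R_1\to\infty$ shows that this set has measure zero. For $\lambda>1$, apply the theorem to finitely many of the sets $\{\lambda^j\le\per<\lambda^{j+1}\}$, $j\in\Z$, with $R_j=\lambda^j$. Exhausting $\Z$ gives $\int\per\,d\nu\le1600\,\lambda\delta$. Now let $\lambda\to1$.
\hfill$\square$

\section{Nilmanifolds and mapping tori}\label{sec-examples}

\subsection{Proof of Theorem \ref{thm-Eg}}\label{sec-Eg}

The functions $x_1,\dots,x_k,t$ are local actions, so $V=\partial/\partial t$ is an integral parallel field on $B_g$. Its return map to $\{t=0\}$ is $g$. Hence $\per(x,t)$ is the minimal period of $x$ under $g$. We apply Corollary \ref{cor-main} in each case.

(a) We have $g^q(x_1,x_2)=(x_1,x_2+qx_1)$. So $\per$ equals the denominator of $x_1$ when $x_1$ is rational, and is infinite otherwise. Take $m_r=\nu(\{x_1=r\})$.

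(b) If $A^qx=x$ on $\T^k$, then $(A^q-1)\tilde x\in\Z^k$ for any lift $\tilde x$. The matrix $A^q-1$ is invertible over $\Q$, so $x$ is rational. Conversely, $A$ permutes the finitely many points of any given order, so each rational point lies on a closed orbit.

(c) If $g$ has no periodic points, then $V$ has no closed orbits. In the example, the first coordinate of $g^q(x)$ is $x_1+q\alpha\ne x_1$.
\hfill$\square$

\medskip
We also check that the symplectic form is integral when $v=0$. In this case $E_g=Y\times\T^1$, where $Y$ is the mapping torus of a linear automorphism of $\T^{2k}$. Each invariant class in $H_1(\T^{2k};\Z)$ is represented by a pointwise fixed straight loop through the origin. By the Wang sequence, $H_2(Y;\Z)$ is generated by fiber classes and by the tori that these loops sweep out. The form $\sum dx_j\wedge d\theta_j$ has integer periods on the fiber classes and vanishes on the tori. Finally, $dt\wedge ds$ is integral.

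\subsection{Proof of Theorem \ref{thm-KT}}

Suppose that a Calabi quasimorphism exists. We will use only Proposition \ref{prop-tube} and (Z1)--(Z4), none of which requires continuity.

The coordinates $(x,y)$ make $KT$ a principal $\T^2$-bundle over $B=\T^2$, with Lagrangian fibers. The fields $\partial_z$ and $\partial_w$ generate the torus action, and their local Hamiltonians are
$$I_1=a_1x+b_1y,\qquad I_2=a_2x+b_2y .$$
Let $Q$ be the matrix of this linear change of variables. For non-zero $m\in\Z^2$, the constant vector field $V_m=Q^{-1}m$ on $\T^2$ is an integral parallel field.

We claim that one of $V_{(1,0)}$, $V_{(0,1)}$, $V_{(1,1)}$ has irrational slope. Otherwise $V_{(1,0)}=\lambda p$ and $V_{(0,1)}=\lambda'p'$, where $p,p'$ are independent rational vectors. Their sum has rational slope, which forces $\lambda/\lambda'\in\Q$. Then $Q$ is a multiple of a rational matrix, contrary to the hypothesis.

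Fix $V=V_m$ with irrational slope. By Dirichlet's theorem there are coprime integers $k,l$ such that, for $\xi=kx+ly:\T^2\to\R/\Z$, the constant $\epsilon=V\xi$ is positive and arbitrarily small.

For $j\in\Z/8$ consider the annulus $O_j=\{|\xi-j/8|<5/12\}$, with the coordinate $t=(\xi-j/8)/\epsilon$. The flow of $V$ identifies $O_j$ with $(-5T,5T)\times S^1$, where $T=1/(12\epsilon)$. The principal bundle is trivial over an annulus, so an angle $\vartheta$ exists as in the proof of Lemma \ref{lem-tube}. Thus $O_j$ is a tube, with core $\{|\xi-j/8|\le1/12\}$.

Choose a smooth partition of unity $\{f_j\}_{j\in\Z/8}$ on $\R/\Z$, independent of $\xi$, with
$$\supp f_j\subset[\,j/8-1/12,\ j/8+1/12\,].$$
Put $C=\max_j\|f_j'\|_\infty$, and let $K$ be the integer part of $1/(8C\epsilon)$. The functions $u_j=K\,f_j\circ\xi$ are supported in the cores, satisfy $|Vu_j|\le1/8$, and have sum $K$. Those with even $j$ have pairwise disjoint supports, and so do those with odd $j$. By (Z3), (Z4) and Proposition \ref{prop-tube},
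$$K=\zeta\Big(\sum_{j\ \mathrm{even}}u_j\circ\pi\Big)+\zeta\Big(\sum_{j\ \mathrm{odd}}u_j\circ\pi\Big)\le2\delta .$$
But $K\to\infty$ as $\epsilon\to0$, which is a contradiction.
\hfill$\square$

\end{document}
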